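# Intermediate disorder directed polymers and the Airy line ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study partition functions of several non-intersecting random walks of length $N$ in a general iid environment at inverse temperature $N^{-\alpha}$. For $\alpha=1/4$, Corwin and Nica showed that each of them converges to the multi-layer extension of the stochastic heat equation. We show that this continuum approximation stays accurate far beyond the critical scaling, jointly in all layers and endpoints. It follows that for $2/17<\alpha<1/4$ the multi-path free energies converge to the Airy line ensemble, and the single-path free energy converges to the directed landscape at any finite set of times. If the third moment of the environment vanishes, $\alpha>1/10$ suffices.

## 1 Introduction

Take the free energy of $d$ non-intersecting directed paths in a random environment, subtract that of $d-1$ paths, and let the endpoint vary. For any light-tailed iid environment, the resulting curves are conjectured to converge to the Airy line ensemble. This is known for some exactly solvable models, including the log-gamma polymer and the continuum polymer [AH].

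Corwin and Nica [CN] proved a weak form of the conjecture for general weights. At inverse temperature $\beta N^{-1/4}$, for one $d$ and one endpoint, the partition function converges to the continuum partition function of O'Connell and Warren [OW]. The case $d=1$ is due to Alberts, Khanin and Quastel [AKQ]. In the same scaling, Nica [Ni] treated the semi-discrete polymer and identified the limit with the KPZ line ensemble of [CH], and Wu [W1] obtained convergence as a process for log-gamma weights.

Airy statistics appear only at lower temperatures, $\beta_N=N^{-\alpha}$ with $\alpha<1/4$. There Krishnan and Quastel [KQ] proved Tracy–Widom fluctuations for weights close to log-gamma. Ransford [Ra] treated general weights for $\alpha>1/5$. Agarwal [Ag] reached $\alpha>2/17$, and $\alpha>1/10$ when the third moment vanishes. These three results concern one path with one endpoint. Universality is also known in the different geometry of thin rectangles; see [ABC].

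In this paper we prove the line ensemble conjecture in both of Agarwal's ranges (Theorem 1.3). As far as we know, for general weights and $\alpha<1/4$ no limit was previously known for two paths, or even for one path with two different endpoints. Our main technical result, Theorem 1.7, is a quantitative and joint version of the theorem of [CN] in which the continuum time may grow as a power of $N$.

The exponent has a simple explanation. The disorder acts on the time scale $\beta^{-4}$, and the polymer spans $T\approx N\beta^4$ such units. With the right coupling constant, the discrete and continuum models differ by about $\beta^3$ per unit. The total error $\beta^3T$ is smaller than the fluctuations $T^{1/3}$ when $\alpha>2/17$.

The proof is a Lindeberg replacement. Unlike [KQ, Ra, Ag], we do not compare with the log-gamma polymer. We replace the lattice itself by the continuum, one time block at a time. The use of blocks slightly shorter than $\beta^{-4}$ comes from [Ra]. Our control of local slopes through dyadic scales is related to the argument of [Ag]. Each replacement is estimated by viewing the lattice moments as a finite difference scheme for the delta Bose gas. The regularity that this needs is derived from the Dunkl-type operators of that system, for which see [EOS].

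### 1.1 Conventions

We write $|\cdot|$ for the Euclidean norm and $g_t(z)=(2\pi t)^{-k/2}e^{-|z|^2/2t}$ for $z\in\mathbb R^k$. Let $\mathbb W^d=\{x_1<\dots<x_d\}$ and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. For $x\in\mathbb R$ and $\theta\in(0,1]$, put
$$\mathbf v_\theta(x)=(x,\,x+2\theta,\dots,x+2\theta(d-1)).$$
A lattice point is a pair $(n,x)\in\mathbb Z^2$ with $n+x$ even. Constants $C,c>0$ may change from line to line and never depend on $N$, which is always large. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$, uniformly in any other parameters.

### 1.2 Main results

**Definition 1.1** (Continuum partition function). Let $\xi$ be space-time white noise and $\gamma>0$. Let $\psi_k$ be the $k$-point correlation function of $d$ non-intersecting Brownian bridges from $(x,\dots,x)$ at time $s$ to $(y,\dots,y)$ at time $t$. Set
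$$\mathcal Z^\gamma_d(s,x;t,y)=\sum_{k\ge0}\gamma^{k/2}\int_{s<t_1<\dots<t_k<t}\int_{\mathbb R^k}\psi_k\ \xi(dt_1,dz_1)\cdots\xi(dt_k,dz_k).\tag{1.1}$$
This is the partition function of [OW] at inverse temperature $\sqrt\gamma$, divided by its mean.

**Definition 1.2** (Discrete partition function). For each $N$, let $W(n,x)$ be iid positive weights with mean $1$ and variance $b^2=b_N^2$. We assume throughout that
$$\limsup_{N\to\infty}\ \|W-1\|_p/b<\infty\quad\text{for every }p<\infty.\tag{1.2}$$
Define
$$\gamma=\frac{2b^2}{1+b^2},\qquad T=\gamma^2N,\qquad \sigma=(T/2)^{1/3},\qquad \kappa=\big|\mathbb E(W-1)^3\big|+b^4.$$
For lattice points $(m,x)$ and $(n,y)$, let $Z_d(m,x;n,y)$ be the average of
$$\prod_{k=m+1}^{n-1}\prod_{i=1}^dW(k,X_i(k))$$
over all $d$-tuples $X$ of non-intersecting simple walks with $X(m)=\mathbf v_1(x)$ and $X(n)=\mathbf v_1(y)$. Put $Z_0=1$. We extend $\log Z_d$ to real $x$ and $y$ by linear interpolation in each variable.

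**Theorem 1.3.** *Suppose that $T\to\infty$ and that $\kappa T^{2/3}\le N^{-\varepsilon}$ for some $\varepsilon>0$.*

*(i) The curves*
$$z\mapsto\frac1\sigma\Big(\log\frac{Z_d}{Z_{d-1}}\big(0,0;N,2\sigma^2z/\gamma\big)+\frac T{24}\Big),\qquad d\in\mathbb N,$$
*converge in distribution to the stationary Airy line ensemble, uniformly on compact subsets of $\mathbb N\times\mathbb R$.*

*(ii) Fix $0=t_0<\dots<t_r=1$. The functions*
$$(x,y)\mapsto\frac1\sigma\Big(\log Z_1\big(\lfloor Nt_i\rfloor,2\sigma^2x/\gamma;\lfloor Nt_k\rfloor,2\sigma^2y/\gamma\big)+\frac{(t_k-t_i)T}{24}\Big)-\frac{(x-y)^2}{t_k-t_i},\qquad i<k,$$
*converge jointly in distribution to the directed landscape $\mathcal L(t_i,x;t_k,y)$ of [DOV], uniformly on compact sets.*

**Corollary 1.4.** *Let $\omega(n,x)$ be iid with mean zero and variance one, and suppose that $\Lambda(\beta)=\log\mathbb Ee^{\beta\omega}$ is finite near $0$. Let $W=e^{\beta_N\omega-\Lambda(\beta_N)}$. The conclusions of Theorem 1.3 hold whenever*
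$$N^{1/4}\beta_N\to\infty\qquad\text{and}\qquad\beta_N\le N^{-2/17-\varepsilon}\ \text{ for some }\varepsilon>0.$$
*If $\mathbb E\omega^3=0$, then $2/17$ can be replaced by $1/10$.*

*Proof.* Taylor expansion gives (1.2), $b\sim\beta_N$ and $\kappa=O(|\mathbb E\omega^3|\beta_N^3+\beta_N^4)$. So $\kappa T^{2/3}$ is $O(\beta_N^{17/3}N^{2/3})$ in general, and $O(\beta_N^{20/3}N^{2/3})$ if $\mathbb E\omega^3=0$. ∎

**Remark 1.5.** The marginal $d=1$, $z=0$ of Corollary 1.4 is the Tracy–Widom theorem of [Ag]. We do not enlarge the range of temperatures in that theorem, and the conjecture at fixed temperature remains open.

At the critical scaling we obtain the main theorem of [CN] jointly in all layers and endpoints.

**Theorem 1.6.** *If $N^{1/4}b\to\beta\in(0,\infty)$, then $Z_d(0,0;N,\sqrt Nz)$ converges in distribution to $\mathcal Z_d^{2\beta^2}(0,0;1,z)$, uniformly on compact sets of $(d,z)\in\mathbb N\times\mathbb R$.*

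Both theorems rest on the following comparison.

**Theorem 1.7.** *Fix $\varepsilon>0$, $D\in\mathbb N$ and $0=t_0<\dots<t_r=1$. Assume that $D^{-1}N^{-1/4}\le b\le DN^{-1/10}$. Let $\mathbb A$ be the set of $a=(d,m,x,n,y)$ such that $d\le D$, the times $m<n$ are among the $\lfloor Nt_i\rfloor$, and $(m,x),(n,y)$ are lattice points with $|x|,|y|\le D\gamma N$. Put*
$$F_a=\log Z_d(m,x;n,y),\qquad \mathcal F_a=\log\mathcal Z^\gamma_d(m,x;n,y).$$
*There are constants $k_*,C,c>0$ with the following property. If $f:\mathbb R^{\mathbb A}\to[-1,1]$ is smooth, $\Theta\le N$, and*
$$\sum_{a_1,\dots,a_k}|\partial_{a_1}\cdots\partial_{a_k}f|\le\Theta\quad\text{everywhere, for }1\le k\le k_*,$$
*then*
$$|\mathbb Ef(F)-\mathbb Ef(\mathcal F)|\le C\Theta\big(N^\varepsilon\kappa T+N^{-c}\big)+C/N.$$

### 1.3 Outline

Section 2 deduces Theorems 1.3 and 1.6 from Theorem 1.7. It then proves Theorem 1.7 from three estimates, Propositions 2.6, 2.7 and 2.8. These are proved in Sections 3, 4 and 5 respectively.

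## 2 Definitions and Proof of Main Results

### 2.1 The continuum polymer

Let $\mathcal G(s,x;t,y)$ be the fundamental solution of $\partial_t\mathcal G=\frac12\partial_y^2\mathcal G+\sqrt\gamma\,\xi\,\mathcal G$. It satisfies the Chapman–Kolmogorov equation [AJRS]. For $x,y\in\mathbb W^d$, put
$$\mathcal K_{s,t}(x,y)=\det[\mathcal G(s,x_i;t,y_j)],\qquad\mathcal P_t(x,y)=\det[g_t(x_i-y_j)].$$
We quote two groups of results.

**Proposition 2.1** ([OW]; [LW, Section 1]). *The ratio $\mathcal K_{s,t}(x,y)/\mathcal P_{t-s}(x,y)$ equals the series (1.1) for non-intersecting bridges from $x$ to $y$. For fixed $s$, it almost surely extends to a continuous, strictly positive function of $t>s$ and $x,y\in\overline{\mathbb W^d}$. When $x$ and $y$ are constant vectors, its value is $\mathcal Z_d^\gamma$.*

**Proposition 2.2.** *As $T\to\infty$, both limits in Theorem 1.3 hold with $\mathcal Z^\gamma_d$ in place of $Z_d$.*

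Indeed, Brownian scaling gives the joint identity in law
$$\mathcal Z_d^\gamma(s,x;t,y)\overset{d}{=}\mathcal Z^1_d(\gamma^2s,\gamma x;\gamma^2t,\gamma y).\tag{2.1}$$
By [Ni, Corollaries 1.7 and 1.9], the curves $\log(\mathcal Z_d^1/\mathcal Z^1_{d-1})(0,0;T,z)-z^2/2T$ form the KPZ line ensemble $\mathcal H^T_d(z)$, up to additive constants of size $O_d(\log T)$. The curves $\sigma^{-1}(\mathcal H_d^T(2\sigma^2z)+T/24)+z^2$ converge locally uniformly in distribution to the stationary Airy line ensemble; see [W2] and [AH, Corollary 25.1]. This gives (i). Part (ii) is [W3, Theorem 1.6], where the convergence is also locally uniform in the two times.

### 2.2 Transfer of limits – proof of Theorems 1.3 and 1.6

The hypotheses of either theorem imply those of Theorem 1.7 for all large $D$. They also give $\sigma\ge c$ and $\kappa T/\sigma\le CN^{-\varepsilon}$ for some $\varepsilon>0$. Apply Theorem 1.7 with $\varepsilon/2$. It shows that
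$$\mathbb Ef(F)-\mathbb Ef(\mathcal F)\to0\quad\text{whenever }\Theta\le\sigma^{-1}(\log N)^C.\tag{2.2}$$

Fix a compact set of parameters. Let $Y$ be the rescaled discrete field on that set; for Theorem 1.6 take logarithms. Let $\mathcal Y$ be the corresponding continuum field, sampled on the same mesh and interpolated in the same way. The mesh size tends to zero. Hence $\mathcal Y$ has the asserted limit, by Proposition 2.2 for Theorem 1.3 and by (2.1) and Proposition 2.1 for Theorem 1.6.

For large $D$, each value of $Y$ is an affine function of $F$ whose coefficients have $\ell^1$ norm at most $C/\sigma$. So (2.2) gives convergence of finite dimensional distributions.

For tightness, fix $\eta>0$. List as $v_1,v_2,\dots$ the differences $Y(p)-Y(p')$ over mesh points of the same curve or sheet with $|p-p'|\le\eta$. There are at most $N^C$ of them. We use a soft maximum, as in [Ch]:
$$G=\lambda^{-1}\log\sum_ie^{\lambda v_i},\qquad\lambda=\log^2N.$$
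It is within $C/\log N$ of $\max_iv_i$, and its $k$-th derivatives in $v$ have $\ell^1$ norm at most $C_k\lambda^{k-1}$. Thus (2.2) applies to a fixed smooth step function of $G$. For every $\epsilon>0$ we obtain
$$\mathbb P\big(\max_i v_i(Y)>3\epsilon\big)\le\mathbb P\big(\max_i v_i(\mathcal Y)>\epsilon\big)+o(1).$$
Tightness of $Y$ now follows from that of $\mathcal Y$. ∎

### 2.3 Hybrid polymers

From now on we work under the hypotheses of Theorem 1.7, with $d\le D$.

**Definition 2.3** (Scales). Put
$$\delta=\min(\varepsilon/3,1/100),\qquad\ell=\lfloor b^{-4}N^{-\delta}\rfloor,\qquad R=\log^3N,\qquad L=\log^4N.$$
Then $N^{1/3}\le\ell\le CN^{1-\delta}$. Choose integers $0=n_0<\dots<n_J=N$ that include every $\lfloor Nt_i\rfloor$ and have consecutive differences in $[\ell,2\ell]$. The intervals between them are *blocks*. A pair $(x,y)$ is *regular* if $|x-y|\le5R\sqrt\ell$. Set
$$\Delta_\ell(x)=\prod_{i<j}\min\Big(1,\frac{x_j-x_i}{\sqrt\ell}\Big),\qquad\mathfrak e(z)=e^{-cL^2-c|z|/N},\qquad\bar g_t=g_t+\mathfrak e.$$
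We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le(\log N)^CB$, possibly after decreasing the constant $c$ in $\mathfrak e$ on the right.

We use the following elementary facts without comment.

- For $1\le s,t\le N$ we have $\bar g_s*\bar g_t\lesssim\bar g_{s+t}$, for both integrals and lattice sums. Also $\bar g_t(z,z')\lesssim\bar g_t(z)\bar g_t(z')$.
- On regular pairs, $\mathfrak e(x-y)\le N^{-1}g_t(x-y)$ for $t\in[\ell,8\ell]$.
- For $|z|\ge L\sqrt\ell$ we have $N^Ce^{-c|z|^2/\ell}\lesssim\mathfrak e(z)$.

**Definition 2.4** (Hybrid kernels). A *lattice state* at time $n$ is a point of $\mathbb W^d\cap(n+2\mathbb Z)^d$. We give each lattice state mass $2^d$ and write sums as integrals. For $d$ independent simple random walks $X$ with $X(m)=x$, let
$$\mathsf K_{m,n}(x,y)=2^{-d}\,\mathbf E\Big[\prod_{k=m}^{n-1}\prod_{i=1}^dW(k,X_i(k));\ \text{no two walks meet},\ X(n)=y\Big].$$
The $j$-th hybrid model uses $\mathsf K$ on the blocks before time $n_j$ and $\mathcal K$ on those after it, with $W$ and $\xi$ independent. Let $K^j_{i,k}$ be the composition of these block kernels from time $n_i$ to time $n_k$. Intermediate states are lattice states at times up to $n_j$, and points of $\mathbb W^d$ with Lebesgue measure afterwards. Put $P^j_{i,k}=\mathbb EK^j_{i,k}$.

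By the Lindström–Gessel–Viennot and Cauchy–Binet formulas,
$$K^j_{i,k}(x,y)=\det\big[K^j_{i,k}(x_p,y_q)\big]_{p,q=1}^d,\tag{2.3}$$
where the entries are the kernels for $d=1$.

**Definition 2.5** (Hybrid free energies). Fix $\theta\in(0,1]$; all estimates will be uniform in $\theta$. Let $a=(d,m,x,n,y)$ with $m=n_{i_0}$ and $n=n_{i_1}$. Start the $j$-th hybrid at $\mathbf x=\mathbf v_1(x)$ if $j>i_0$, and at $\mathbf x=\mathbf v_\theta(x)$ otherwise. End it at $\mathbf y=\mathbf v_1(y)$ if $j\ge i_1$, and at $\mathbf y=\mathbf v_\theta(y)$ otherwise. Put
$$H_a^j=K^j_{i_0,i_1}(\mathbf x,\mathbf y),\qquad F^j_a=\log\big(H_a^j/\mathbb EH_a^j\big).$$
A *skeleton* is a sequence of states $x^{i_0}=\mathbf x,\ x^{i_0+1},\dots,x^{i_1}=\mathbf y$. Let $Q^j_a$ be the probability measure on skeletons with density proportional to $\prod_hK^j_{h,h+1}(x^h,x^{h+1})$.

### 2.4 Block replacement – proof of Theorem 1.7

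The first estimate says that over a few blocks every hybrid is close to free non-intersecting Brownian motion.

**Proposition 2.6.** *Let $1\le k-i\le4$ and $\tau=n_k-n_i$. Fix $p\ge2$. The following hold uniformly in $j$.*

*(a) For all $x,y\in\mathbb W^d$, we have $\mathcal P_\tau(x,y)\ge c\,\Delta_\ell(x)\Delta_\ell(y)g_\tau(x-y)$.*

*(b) For regular pairs of states,*
$$\frac{P^j_{i,k}(x,y)}{\mathcal P_\tau(x,y)}=1+\tilde O(\ell^{-1}),\qquad\Big\|\frac{K^j_{i,k}(x,y)}{\mathcal P_\tau(x,y)}-1\Big\|_p\le C_pN^{-\delta/5}.$$

*(c) If $k=i+1$, then $\|K^j_{i,k}(x,y)\|_p\lesssim\Delta_\ell(x)\Delta_\ell(y)\bar g_\tau(x-y)$ for all states $x,y$.*

*(d) If $x\in\mathbb R$ and $(\mathbf v_1(x),y)$ is regular, then*
$$\mathcal P_\tau(\mathbf v_\theta(x),y)=\theta^{d(d-1)/2}\,\mathcal P_\tau(\mathbf v_1(x),y)\big(1+\tilde O(\ell^{-1/2})\big).$$

The second says that only regular pairs matter.

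**Proposition 2.7.** *W.o.p., $Q_a^j\big(\max_h|x^{h+1}-x^h|>R\sqrt\ell\,\big)\le N^{-10}$. The same bound holds for the deterministic measure defined with $P$ in place of $K$.*

The third compares single-path moments.

**Proposition 2.8.** *Fix $M$ and let $\tau=n_{j+2}-n_j$. For all $z\in(n_j+2\mathbb Z)^M$ and $y\in\mathbb R^M$, in any order and with repetitions allowed,*
$$\Big|\mathbb E\prod_{i=1}^MK^{j+1}_{j,j+2}(z_i,y_i)-\mathbb E\prod_{i=1}^MK^{j}_{j,j+2}(z_i,y_i)\Big|\lesssim(\kappa+\ell^{-1})\,\bar g_\tau(z-y).$$

This bound does not vanish when two paths come close, whereas the determinants do. We recover the missing factors by adding one block on each side.

**Lemma 2.9.** *Fix $k$ and let $\tau=n_{j+3}-n_{j-1}$. For regular pairs $(x^h,y^h)$, $h\le k$, of any dimensions $d_h\le D$,*
$$\Big|\mathbb E\prod_{h}K^{j+1}_{j-1,j+3}(x^h,y^h)-\mathbb E\prod_hK^j_{j-1,j+3}(x^h,y^h)\Big|\lesssim(\kappa+\ell^{-1})\prod_h\mathcal P_\tau(x^h,y^h).$$

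*Proof.* Write each kernel as an integral over the states $z^h$ at time $n_j$ and $w^h$ at time $n_{j+2}$. The first block, the two middle blocks and the last block are independent. The outer two are the same in both models.

Expand the middle kernels by (2.3) and apply Proposition 2.8 with $M=\sum d_h$. For ordered vectors, $|z-\pi w|\ge|z-w|$ for every permutation $\pi$. So the middle moments differ by
$$\tilde O\Big((\kappa+\ell^{-1})\prod_h\bar g_{n_{j+2}-n_j}(z^h-w^h)\Big).$$
Bound the outer moments by Hölder's inequality and Proposition 2.6(c), and use $\Delta_\ell(z^h),\Delta_\ell(w^h)\le1$. Integrating over $z^h$ and $w^h$ gives the bound
$$(\kappa+\ell^{-1})\prod_h\Delta_\ell(x^h)\Delta_\ell(y^h)\bar g_\tau(x^h-y^h).$$
Now apply Proposition 2.6(a). ∎

*Proof of Theorem 1.7.* We compare $F^j$ with $F^{j+1}$ and sum over $j$. Since $|\mathbb A|\le CN^2$, statements that hold w.o.p. do so for all $a$ at once.

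*Step 1: reduction to a window.* The coordinate $F_a^j$ changes at step $j$ only if $i_0\le j<i_1$. For such $a$, let $[i,k]=[j-1,j+3]\cap[i_0,i_1]$ and $\tau=n_k-n_i$. Write
$$H^j_a=\iint u(dx)\,K^j_{i,k}(x,y)\,v(dy).$$
The positive measures $u$ and $v$ are given by the kernels before and after the window, or are unit atoms if the window reaches an endpoint. They are independent of each other and of the noise in the window.

Suppose first that $j\ne i_0$ and $j+1\ne i_1$. Then $u$ and $v$ are the same for $H_a^{j+1}$. Let $A_a$ be the mass that $u(dx)\mathcal P_\tau(x,y)v(dy)$ gives to regular pairs, and let $\nu_a$ be the normalized restriction of this measure to regular pairs. Put
$$B_a=\log\frac{A_a}{\mathbb EA_a},\qquad X_a=\int\frac{K^j_{i,k}}{\mathcal P_\tau}\,d\nu_a,\qquad X_a'=\int\frac{K^{j+1}_{i,k}}{\mathcal P_\tau}\,d\nu_a.$$
By Proposition 2.7, $H_a^j=A_aX_a(1+O(N^{-10}))$ w.o.p. Its deterministic version and Proposition 2.6(b) give $\mathbb EH_a^j=(1+\tilde O(\ell^{-1}))\mathbb EA_a$. The same holds for $j+1$. Hence w.o.p.
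$$F^j_a=B_a+\log X_a+\tilde O(\ell^{-1}),\qquad F_a^{j+1}=B_a+\log X'_a+\tilde O(\ell^{-1}).\tag{2.4}$$
Conditionally on the noise outside the window, Minkowski's inequality and Proposition 2.6(b) give
$$\|X_a-1\|_p+\|X'_a-1\|_p\le C_pN^{-\delta/5}.\tag{2.5}$$
In particular,
$$|F_a^{j+1}-F_a^j|\le CN^{-\delta/6}\quad\text{w.o.p.}\tag{2.6}$$

If $j=i_0$ or $j+1=i_1$, then one atom moves between $\mathbf v_\theta$ and $\mathbf v_1$. In both models, restrict the other end of the window to within $\frac92R\sqrt\ell$ of $\mathbf v_1$; Proposition 2.7 allows this. By Proposition 2.6(d) and the symmetry of $\mathcal P_\tau$, the move changes $B_a$ by $\tilde O(\ell^{-1/2})$, because the power of $\theta$ cancels. So (2.6) holds in these cases too.

*Step 2: exceptional steps.* Call $j$ exceptional if one of $n_{j-1},\dots,n_{j+3}$ is among the times $\lfloor Nt_i\rfloor$. There are at most $5(r+1)$ such steps. By (2.6), each changes $\mathbb Ef$ by at most $C\Theta N^{-\delta/6}+N^{-10}$.

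*Step 3: the other steps.* Now the time interval of each $a$ either contains the window $[n_{j-1},n_{j+3}]$ or is disjoint from it. Condition on the noise outside this window. This fixes every $B_a$ and $\nu_a$, and all coordinates that do not change.

Let $\Phi(X)=f(B+\log X)$, with the unchanged coordinates held fixed. When all $X_a\in[\frac12,2]$, the derivatives of $\Phi$ of orders $1,\dots,k_*$ have $\ell^1$ norm at most $C\Theta$. Take $k_*=\lceil66/\delta\rceil$ and replace $\Phi$ by its Taylor polynomial of degree $k_*-1$ at $X=1$.

On the event $\max_a|X_a-1|\le N^{-\delta/6}$, the error is at most $C\Theta N^{-11}$. By (2.5) and Cauchy–Schwarz, the complementary event contributes $O(N^{-10})$ to the expected error. The same applies to $X'$.

Integrating Lemma 2.9 against $\nu_{a_1}\otimes\dots\otimes\nu_{a_k}$ gives, for the conditional expectations,
$$\big|\mathbb E[X_{a_1}\cdots X_{a_k}]-\mathbb E[X'_{a_1}\cdots X'_{a_k}]\big|\lesssim\kappa+\ell^{-1},\qquad k<k_*.$$
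The non-constant coefficients of the Taylor polynomial have $\ell^1$ norm at most $C\Theta$. Together with (2.4), this yields
$$|\mathbb Ef(F^{j+1})-\mathbb Ef(F^j)|\lesssim\Theta(\kappa+\ell^{-1})+N^{-10}.$$

*Step 4: summation.* We have $J\le CTN^\delta$ and $\ell^{-1}\le2\kappa N^\delta$. So the asserted bound holds for $|\mathbb Ef(F^J)-\mathbb Ef(F^0)|$.

The variable $F^J_a$ differs from $F_a$ only by the logarithms of the $d$ weights at the starting points. These are $O(b^{1/2})$ w.o.p. by (1.2). Finally, $F^0\to\mathcal F$ almost surely as $\theta\to0$, by Proposition 2.1. ∎

## 3 Non-intersecting Bridges on a Short Window

In this section $\tau\in[\ell,8\ell]$ unless stated otherwise.

### 3.1 Kernels without disorder

**Lemma 3.1.** *Let $\Phi(x,y)$ be entire on $\mathbb C^{2d}$ and antisymmetric in $x$ and in $y$. Let $x,y\in\mathbb W^d$, $\rho\ge1$ and $r=\sqrt\ell/\rho$. Then*
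$$|\Phi(x,y)|\le C\rho^{d(d-1)}\Delta_\ell(x)\Delta_\ell(y)\sup|\Phi|,$$
*where the supremum is over the closed polydisc of radius $r$ about $(x,y)$.*

*Proof.* Let $e=(1,\dots,d)/d$ and $\varphi(\zeta)=\Phi(x+\zeta re,y+\zeta re)$. The function $\Phi(x,y)/(\Delta(x)\Delta(y))$ is entire. Hence the zeros of $\varphi$, counted with multiplicity, include the numbers
$$-\frac{d(x_j-x_i)}{r(j-i)},\qquad-\frac{d(y_j-y_i)}{r(j-i)},\qquad i<j.$$
By Jensen's formula, $|\varphi(0)|$ is at most $\sup_{|\zeta|\le1}|\varphi|$ times the product of $\min(1,|\zeta|)$ over these zeros. ∎

The next lemma contains parts (a) and (d) of Proposition 2.6. Sharper two-sided bounds than (3.1) are given in [GS].

**Lemma 3.2.** *For $x,y\in\mathbb W^d$,*
$$c\le\frac{\mathcal P_\tau(x,y)}{\Delta_\ell(x)\Delta_\ell(y)g_\tau(x-y)}\le C\Big(1+\frac{|x-y|}{\sqrt\ell}\Big)^{d(d-1)}.\tag{3.1}$$
*Moreover, Proposition 2.6(d) holds.*

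*Proof.* For the upper bound, apply Lemma 3.1 with $\rho=1+|x-y|/\sqrt\ell$. Since $|x-\pi y|\ge|x-y|$ and $r|x-y|\le\ell$, every term of the determinant is at most $Cg_\tau(x-y)$ on the polydisc.

The Harish-Chandra–Itzykson–Zuber formula states that
$$\mathcal P_\tau(x,y)=c_d\,\tau^{-d^2/2}\Delta(x)\Delta(y)\int_{U(d)}e^{-\|\operatorname{diag}x-U(\operatorname{diag}y)U^*\|_{HS}^2/2\tau}\,dU.\tag{3.2}$$
The ratio $\mathcal P_\tau(x,y)/g_\tau(x-y)$ is the probability that independent bridges do not meet. It increases with the gaps of $x$ and of $y$, and does not change when either vector is translated. So we may shrink every adjacent gap larger than $\sqrt\ell$ to $\sqrt\ell$, which preserves $\Delta_\ell$, and then assume $|x|,|y|\le C\sqrt\ell$. The lower bound now follows from (3.2).

For (d), the matrices $\operatorname{diag}\mathbf v_\theta(x)$ and $\operatorname{diag}\mathbf v_1(x)$ are both within $O(1)$ of the scalar matrix $x$. The two exponents in (3.2) therefore differ by $O(R/\sqrt\ell)$, uniformly in $U$. ∎

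**Lemma 3.3.** *In the setting of Proposition 2.6, if $|x-y|\le L\sqrt\ell$ then*
$$P^j_{i,k}(x,y)=\mathcal P_\tau(x,y)\big(1+\tilde O(\ell^{-1})\big).$$

*Proof.* The window consists of $s$ lattice steps followed by continuum time $t=\tau-s$. We may assume that $s\ge\ell$, and either $t=0$ or $t\ge\ell$. Then $P^j_{i,k}(x,y)=\det[q(y_p-x_{p'})]$, where
$$q(z)=\frac1{2\pi}\int_I(\cos\zeta)^s\,e^{-t\zeta^2/2}e^{\mathrm i\zeta z}\,d\zeta.$$
Here $I=[-\frac\pi2,\frac\pi2]$ if $t=0$, and $I=\mathbb R$ otherwise. The function $q$ is entire. We compare it with the Fourier integral for $g_\tau(z)$ when $|\operatorname{Im}z|\le\sqrt\ell$.

Let $\tau\lambda$ be the point of $[-10L\sqrt\ell,10L\sqrt\ell]$ nearest to $\operatorname{Re}z$. In both integrals, restrict to $[-1,1]$ and shift this segment by $\mathrm i\lambda$. Since $\lambda\operatorname{Re}z\ge0$, the errors are $O(e^{-c\ell})$.

For $\zeta=u+\mathrm i\lambda$ with $|u|\le1$, both $|\cos\zeta|$ and $|e^{-\zeta^2/2}|$ are at most $e^{\lambda^2/2-cu^2}$, and the two functions differ by $O(|\zeta|^4)$. So the integrands differ by at most
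$$C\ell|\zeta|^4\exp\big(\tau\lambda^2/2-\lambda\operatorname{Re}z-c\ell u^2+|u|\sqrt\ell\big).$$
Integrating over $u$ gives
$$|q(z)-g_\tau(z)|\lesssim\ell^{-1}g_\tau(\operatorname{Re}z)+e^{-6L^2}.$$
Since $g_\tau(x-y)\ge N^{-C}e^{-L^2/2}$, the two determinants differ by $\tilde O(\ell^{-1}g_\tau(x-y))$ on the polydisc of radius $\sqrt\ell/L$. Apply Lemma 3.1 to their difference, and then the lower bound in (3.1). ∎

On a lattice block, Hoeffding's inequality gives $P(x,y)\le e^{-|x-y|^2/2\tau}$. Lattice states also satisfy $\Delta_\ell\ge N^{-C}$. Combining these facts with the last two lemmas, a single block of either kind satisfies, for all states $x,y$,
$$P(x,y)\lesssim\Delta_\ell(x)\Delta_\ell(y)\,\bar g_\tau(x-y),\tag{3.3}$$
$$P(x,y)\le N^C\Delta_\ell(x)\Delta_\ell(y)\,e^{-(1-1/N)|x-y|^2/2\tau}.\tag{3.4}$$

### 3.2 Overlap times – proof of Proposition 2.6

As in [OW, CN], the effect of the disorder is controlled by the overlap of two independent ensembles. We need bounds that are uniform in the endpoints. They come from the observation that non-intersection does not constrain the common motion of the paths.

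We use Khas'minskii's lemma in the following form. Let $O$ be a non-negative additive functional of a Markov chain. Suppose that the expected value of its present and future terms is at most $a$, from every time and state. Then $\mathbf EO^k\le k!\,a^k$.

**Lemma 3.4.** *Fix $p\ge2$. For all $x,y\in\mathbb W^d$ and all $0<\tau\le\gamma^{-2}$,*
$$\|\mathcal K_{0,\tau}(x,y)/\mathcal P_\tau(x,y)-1\|_p\le C_p(\gamma^2\tau)^{1/4}.\tag{3.5}$$
*On a single block of either kind, for all states $x,y$,*
$$\|K(x,y)-P(x,y)\|_p\le C_pN^{-\delta/5}P(x,y)+\Delta_\ell(x)\Delta_\ell(y)\,\mathfrak e(x-y).\tag{3.6}$$

*Proof. Continuum blocks.* The centre of mass of the non-intersecting bridges is a Brownian bridge with variance parameter $1/d$, independent of the positions relative to it. Hence
$$\psi_k\le C^k\sqrt\tau\,\big(t_1(t_2-t_1)\cdots(\tau-t_k)\big)^{-1/2}.$$
Also $\int\psi_k\,dz=d^k$. The Dirichlet integral then gives $\|\psi_k\|_2^2\le C^k\tau^{k/2}/\Gamma(\frac{k+1}2)$. By hypercontractivity, the left side of (3.5) is at most $\sum_{k\ge1}((p-1)\gamma)^{k/2}\|\psi_k\|_2$. This proves (3.5). On a block $\gamma^2\tau\le CN^{-\delta}$, so (3.6) follows.

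*Lattice blocks.* If $\mathbb E[V\mid U]=0$, then $\|U+V\|_p^2\le\|U\|_p^2+(p-1)\|V\|_p^2$; see [Ri]. Apply this one variable at a time to a multilinear polynomial in the $W-1$. For any finite measure $\mu$ on non-intersecting trajectories, it gives
$$\Big\|\int\Big(\prod_{v\in X}W(v)-1\Big)\mu(dX)\Big\|_p^2\le\sum_{A\ne\emptyset}(C_pb^2)^{|A|}\mu(A\subset X)^2\le\iint\big(e^{C_pb^2O}-1\big)\,\mu(dX)\mu(dX').\tag{3.7}$$
Here $A$ ranges over sets of space-time sites, and $O$ is the number of sites common to $X$ and $X'$.

Call a step *parallel* if all $d$ walks move in the same direction. Let $h=\lceil N^{\delta/10}\rceil$. Call a trajectory *good* if every $h$ consecutive steps include a parallel step, and there are at least $2^{-d-1}\tau$ parallel steps in each direction.

Independent walks fail to be good with probability at most $e^{-N^c}$. For two independent families of independent walks, Khas'minskii's lemma gives $\mathbf Ee^{cO/\sqrt\ell}\le2$. Since $b^2\sqrt\ell\to0$, (3.7) and Cauchy–Schwarz show that trajectories which are not good contribute at most $e^{-N^c}$ to $\|K-P\|_p$. They contribute nothing unless $|x-y|\le2\ell\sqrt d$. This is covered by the last term of (3.6).

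The *shape* of a trajectory records which steps are parallel and the values of all the other steps. Given the shape,
$$X_i(n)=\varphi_i(n)+S(k(n)),$$
where $\varphi_i$ is fixed, $k(n)$ counts the parallel steps so far, and $S$ is a $\pm1$ path of some length $m$. The shape and the endpoint $y$ determine $S(m)$. They also determine whether $X$ is good and whether it is non-intersecting. Given these data, $S$ is uniform among paths with that endpoint.

Fix a good non-intersecting shape, and let $X,X'$ be independent samples with that shape. Given $X'$, we have
$$O\le\sum_{k=0}^m\chi_k(S(k)),\qquad\text{where }\chi_k\ge0\text{ and }\sum_s\chi_k(s)\le d^2h.$$
The proportion of up-steps of $S$ lies in $[2^{-d-1},1-2^{-d-1}]$. By the local limit theorem, the first half of $S$ has bounded density with respect to the random walk with that step probability. So does the reversed second half. The $k$-step transition probabilities of this walk are at most $C(k+1)^{-1/2}$.

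Khas'minskii's lemma, applied to each half, gives $\mathbf EO^k\le k!\,(Ch\sqrt\ell)^k$. So when $\mu$ is the conditional law given the shape, the right side of (3.7) is at most $C_pb^2h\sqrt\ell\le C_pN^{-2\delta/5}$. Summing over shapes by Minkowski's inequality proves (3.6). ∎

*Proof of Proposition 2.6.* Parts (a) and (d) are in Lemma 3.2, and the first half of (b) is Lemma 3.3. Part (c) follows from (3.3) and (3.6).

For the second half of (b), write each of the at most four block kernels as $P+(K-P)$ and expand. Independence, Minkowski's inequality, (3.3) and (3.6) give
$$\|K^j_{i,k}(x,y)-P^j_{i,k}(x,y)\|_p\le C_pN^{-\delta/5}P^j_{i,k}(x,y)+\tilde O\big(\Delta_\ell(x)\Delta_\ell(y)\mathfrak e(x-y)\big).$$
On regular pairs the last term is $\tilde O(N^{-1}\mathcal P_\tau(x,y))$, by (a). ∎

## 4 Slopes of the Hybrid Polymer – proof of Proposition 2.7

Fix $i_0\le i<k\le i_1$ with $m=k-i\ge2$. Let $\bar x^h$ be the linear interpolation between $x^i$ and $x^k$ at time $n_h$. Call $(x^i,x^k)$ *flat* if
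$$\frac{|x^k-x^i|}{n_k-n_i}\le\frac R{4\sqrt\ell}.$$
Let $\mathcal B_{i,k}$ be the set of skeletons for which $(x^i,x^k)$ is flat but
$$|x^h-\bar x^h|\ge m\sqrt\ell\log N\quad\text{at }h=\lfloor(i+k)/2\rfloor.$$

**Lemma 4.1.** *W.o.p., $Q^j_a(\mathcal B_{i,k})\le N^{-20}$.*

*Proof.* Condition on the noise outside $[n_i,n_k]$. It enters through measures $u$ and $v$, as in Section 2.4. Put
$$\mathcal E=\sum_{h=i}^{k-1}\frac{|x^{h+1}-x^h|^2}{2(n_{h+1}-n_h)},\qquad\mathcal E_0=\frac{|x^k-x^i|^2}{2(n_k-n_i)},$$
$$U=\iint_{\rm flat}\Delta_\ell(x^i)\Delta_\ell(x^k)\,e^{-\mathcal E_0}\,u(dx^i)\,v(dx^k).$$

*Upper bound on the weight of $\mathcal B_{i,k}$.* On this set, $\mathcal E_0\le mR^2$ and $\mathcal E\ge\mathcal E_0+\frac14m\log^2N$. Apply (3.4) on each block, and keep a factor $e^{-\mathcal E/N}$ to integrate over the intermediate states. That integral is at most $N^{Cm}$. So the expected unnormalized weight of $\mathcal B_{i,k}$ is at most
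$$N^{Cm}e^{-m\log^2N/5}\,U.$$
By Markov's inequality, the weight itself is w.o.p. at most $e^{-m\log^2N/10}U$.

*Lower bound on $H_a^j$.* Consider the skeletons on $[i,k]$ with flat endpoints whose intermediate states have all gaps at least $1$ and satisfy $|x^h-\bar x^h|\le10d^2$. Since $\bar x^h\in\mathbb W^d$, each intermediate state ranges over a set of measure at least $1$. To see this, round $\bar x^h$ down to the lattice, add $2p$ to its $p$-th coordinate, and in the continuum take the unit cube centred there.

All consecutive pairs of such a skeleton are regular. By Proposition 2.6(a) and (b),
$$\prod_hP^j_{h,h+1}(x^h,x^{h+1})\ge N^{-Cm}\Delta_\ell(x^i)\Delta_\ell(x^k)e^{-\mathcal E_0}.$$
By Proposition 2.6(b), each fixed skeleton in this set satisfies $K\ge P/2$ on all its blocks w.o.p. Apply Fubini's theorem and Markov's inequality to the finite measure $u\,(\prod P)\,v$ on the set. W.o.p., skeletons with this property carry at least half of its mass. Hence $H^j_a\ge N^{-Cm}U$ w.o.p.

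Dividing the two bounds proves the lemma. ∎

*Proof of Proposition 2.7.* Bisect $[i_0,i_1]$ repeatedly until single blocks remain. This takes at most $2\log N$ generations. By Lemma 4.1, w.o.p. the union of the corresponding sets $\mathcal B_{i,k}$ has $Q_a^j$-measure at most $N^{-10}$.

Take a skeleton outside this union. Its slope over $[i_0,i_1]$ is at most $C\gamma\le C/\sqrt\ell$. If an interval is flat, the slopes over its two halves differ from its own by at most $3\log N/\sqrt\ell$. By induction, every interval in the bisection has slope at most $C\log^2N/\sqrt\ell$, and so is flat. For single blocks this gives $|x^{h+1}-x^h|\le R\sqrt\ell$.

The same proof applies with $P$ in place of $K$. ∎

## 5 Moments and the Delta Bose Gas

Fix $M$ and $y\in\mathbb R^M$, and let
$$w_t(z)=\mathbb E\prod_{i=1}^M\mathcal G(0,z_i;t,y_i)=\mathbb E\prod_{i=1}^M\mathcal G(0,y_i;t,z_i).$$
The equality is time reversal of the noise. The function $w$ is continuous for $t>0$. By Hölder's inequality and (3.5),
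$$0\le w_t(z)\le Cg_t(z-y)\qquad\text{for }t\le\gamma^{-2}.\tag{5.1}$$
Apply Itô's formula to $\prod_i\int\mathcal G(0,y_i;t,z)\phi_i(z)\,dz$ for test functions $\phi_i$. It shows that, in the sense of distributions,
$$\partial_tw=\tfrac12\nabla^2w+\gamma\sum_{i<j}\delta_0(z_i-z_j)\,w.\tag{5.2}$$
We do not assume that $w$ is symmetric in $z$.

### 5.1 Regularity up to the walls

The *walls* are the hyperplanes $\{z_i=z_j\}$. The *chambers* are the components of their complement.

**Lemma 5.1.** *Let $\gamma r\le1$. Let $w$ be a bounded continuous solution of (5.2) on $(t_0-r^2,t_0+r^2)\times B(z_0,r)$. Near $(t_0,z_0)$, the function $w$ is smooth on each closed chamber, and $w\exp\big(\frac\gamma2\sum_{i<j}|z_i-z_j|\big)$ is $C^1$ in $z$. Derivatives taken within any closed chamber satisfy*
$$|\partial_z^\alpha w(t_0,z_0)|\le C_{\alpha,M}\,r^{-|\alpha|}\sup|w|.$$

*Proof.* By scaling, assume that $r=1$ and $\gamma\le1$. A *solution* will mean a continuous distributional solution of (5.2).

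*Step 1: a symmetric ball.* Let $A=8M^{3/2}$. By the pigeonhole principle, there is $\lambda\in\{1,A^{-1},\dots,A^{1-M}\}$ such that none of the $M-1$ gaps between consecutive ordered coordinates of $z_0$ lies in $(\lambda/A,\lambda]$. Group the coordinates joined by gaps at most $\lambda/A$, and write $i\sim j$ for distinct indices in the same group. Let $z_*$ be obtained by replacing each coordinate by the mean of its group.

Then $|z_0-z_*|\le\lambda/8$. The ball $B(z_*,\lambda/4)$ meets only walls with $i\sim j$. It is invariant under the corresponding transpositions $s_{ij}$, and each $s_{ij}w$ is a solution there. We work on this ball.

*Step 2: one derivative.* Let $\Psi=\exp\big(-\frac\gamma2\sum_{i<j,\,i\sim j}|z_i-z_j|\big)$. The vector field $\mathbf b=\nabla\log\Psi$ is bounded, and
$$\tfrac12\nabla^2\Psi+\gamma\sum_{i<j}\delta_0(z_i-z_j)\Psi=\tfrac12|\mathbf b|^2\Psi.$$
The last term of (5.2) is a sum of first derivatives of bounded functions, so $\nabla w\in L^2_{\rm loc}$. Therefore $\varphi=w/\Psi$ is a weak solution of
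$$\partial_t\varphi=\tfrac12\nabla^2\varphi+\mathbf b\cdot\nabla\varphi+\tfrac12|\mathbf b|^2\varphi.$$
This is the heat equation with bounded lower order coefficients. By interior $L^p$ estimates [Li, Chapter VII], the second spatial derivatives of $\varphi$ are locally in every $L^p$ with $p<\infty$. Moreover $\nabla\varphi$ is continuous, and it is bounded by $C\sup|w|$ on smaller cylinders.

*Step 3: Dunkl operators preserve solutions.* Define
$$\mathcal D_iw=\partial_iw+\frac\gamma2\sum_{j\sim i}\operatorname{sgn}(z_i-z_j)\,s_{ij}w=\Psi\Big(\partial_i\varphi+\frac\gamma2\sum_{j\sim i}\operatorname{sgn}(z_i-z_j)(s_{ij}\varphi-\varphi)\Big).$$
Since $s_{ij}\varphi-\varphi$ vanishes on $\{z_i=z_j\}$, the function $\mathcal D_iw$ is continuous and has gradient in $L^2_{\rm loc}$. We claim that it is a solution. This is clear away from the walls.

Consider a point on exactly one wall $\{z_p=z_q\}$. Put $\zeta=z_p-z_q$ and $\partial_\zeta=\frac12(\partial_p-\partial_q)$. Then $\frac12\nabla^2$ equals $\partial_\zeta^2$ plus derivatives tangent to the wall.

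Near this point, tangential derivatives of $w$ are solutions by translation invariance. So are the terms of the sum with $\{i,j\}\ne\{p,q\}$, because their signs are locally constant. It remains to consider
$$\partial_\zeta w+\tfrac\gamma2\operatorname{sgn}(\zeta)s_{pq}w=\big[\partial_\zeta w_e+\tfrac\gamma2\operatorname{sgn}(\zeta)w_e\big]+\big[\partial_\zeta w_o-\tfrac\gamma2\operatorname{sgn}(\zeta)w_o\big],$$
where $w_e$ and $w_o$ are the even and odd parts of $w$ in $\zeta$.

The first bracket is odd, is continuous by Step 2, and solves the heat equation off the wall. By the reflection principle it solves the heat equation across the wall. It vanishes on the wall, so it is a solution.

The function $w_o$ is a solution that vanishes on the wall. It therefore solves the heat equation and is smooth. So the second bracket, call it $v$, satisfies
$$(\partial_t-\tfrac12\nabla^2)v=\gamma\,\delta_0(\zeta)\,\partial_\zeta w_o=\gamma\,\delta_0(\zeta)\,v.$$

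Thus $\mathcal D_iw$ is a solution outside a finite union of subspaces of codimension two. Such a set has zero $H^1$ capacity. That is, there are cutoffs $0\le\chi_n\le1$ that vanish near it and tend to $1$, both in $H^1_{\rm loc}$ and pointwise off it. Multiply a test function by $\chi_n$ in the weak form of (5.2) and let $n\to\infty$. This proves the claim.

*Step 4: iteration.* In each chamber, $\partial_iw$ is a linear combination, with bounded constant coefficients, of the solutions $\mathcal D_iw$ and $s_{ij}w$. These are bounded by $C\sup|w|$ on a smaller cylinder. By induction, every spatial derivative of $w$ agrees in each chamber with a solution that obeys the stated bound. Time derivatives are given by the heat equation. ∎

### 5.2 Consistency of the lattice scheme – proof of Proposition 2.8

One lattice step acts on $M$-th moments by
$$\mathsf T\phi(z)=V(z)\,2^{-M}\sum_{\eta\in\{\pm1\}^M}\phi(z+\eta),\qquad V(z)=\mathbb E\prod_{i=1}^MW(0,z_i).$$
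Here the coordinates of $z$ are integers of the same parity. Let $\mathfrak n(z)$ be the number of pairs $i<j$ with $z_i=z_j$. By (1.2), $\mathbb EW^k=1+\binom k2b^2+O(\kappa)$. Hence
$$V(z)=1+\mathfrak n(z)b^2+O(\kappa),\tag{5.3}$$
with no error term when $\mathfrak n(z)\le1$.

**Lemma 5.2.** *For $t\in[\ell,4\ell]$,*
$$|\mathsf Tw_t(z)-w_{t+1}(z)|\lesssim\bar g_{t+1}(z-y)\cdot\begin{cases}\ell^{-2}&\text{if }\mathfrak n(z)=0,\\ \ell^{-3/2}&\text{if }\mathfrak n(z)=1,\\ \kappa+\ell^{-1}&\text{if }\mathfrak n(z)\ge2.\end{cases}$$

*Proof.* Apply Lemma 5.1 with $r=\sqrt\ell/L$, together with (5.1). If $|z-y|\le L\sqrt\ell$, the Gaussian in (5.1) varies by a bounded factor over the cylinder. Otherwise it is $\tilde O(\mathfrak e(z-y))$ there. So on $[t,t+1]\times(z+[-1,1]^M)$, within each chamber,
$$|\partial_t^k\partial_z^\alpha w|\lesssim\ell^{-k-|\alpha|/2}\,\bar g_{t+1}(z-y).$$
We omit the factor $\bar g_{t+1}(z-y)$ from the errors below. Unequal coordinates of $z$ differ by at least $2$. So the interior of the cube $z+[-1,1]^M$ meets only walls that pass through $z$.

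*Case $\mathfrak n=0$.* The cube lies in one closed chamber, and the odd moments of $\eta$ vanish. By Taylor's formula, both $\mathsf Tw_t(z)$ and $w_{t+1}(z)$ equal $w+\frac12\nabla^2w+\tilde O(\ell^{-2})$.

*Case $\mathfrak n=1$, say $z_1=z_2$.* Symmetrizing $w$ in its first two coordinates changes neither term. After doing so we may sort $\eta$ so that $\eta_1\ge\eta_2$. All the points $z+\eta$ then lie in one closed chamber. In that chamber, the $C^1$ statement of Lemma 5.1 gives $(\partial_1-\partial_2)w=-\gamma w$ at $z$.

The sorted vector $\eta$ has mean $(\frac12,-\frac12,0,\dots,0)$, and its matrix of second moments is the identity. Therefore
$$\mathsf Tw_t(z)=(1+b^2)\big((1-\tfrac\gamma2)w+\partial_tw\big)+\tilde O(\ell^{-3/2}).$$
Our choice of $\gamma$ is exactly the solution of $(1+b^2)(1-\frac\gamma2)=1$. So the difference from $w_{t+1}(z)$ is $b^2\partial_tw+\tilde O(\ell^{-3/2})$. This is $\tilde O(\ell^{-3/2})$, since $b^2\le\ell^{-1/2}$.

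*Case $\mathfrak n\ge2$.* Let $\varphi(z')=w_t(z')\exp\big(\frac\gamma2\sum|z'_i-z'_j|\big)$, where the sum is over the pairs that coincide in $z$. On the cube, $\varphi$ is $C^1$ and piecewise smooth. Since $\gamma\le2\ell^{-1/2}$, its first derivatives are $\tilde O(\ell^{-1/2})$ and its second derivatives are $\tilde O(\ell^{-1})$. The mean of $|\eta_i-\eta_j|$ is $1$, so
$$2^{-M}\sum_\eta w_t(z+\eta)=\big(1-\tfrac{\gamma}2\mathfrak n\big)w_t(z)+\tilde O(\ell^{-1}).$$
Multiply by (5.3), and use $\gamma/2=b^2+O(b^4)$ and $w_{t+1}(z)=w_t(z)+\tilde O(\ell^{-1})$. ∎

*Proof of Proposition 2.8.* Let $s=n_{j+1}-n_j$. The two moments are $\mathsf T^sw_{\tau-s}(z)$ and $w_\tau(z)$. Their difference is
$$\sum_{n=0}^{s-1}\mathsf T^n\big(\mathsf Tw_{\tau-n-1}-w_{\tau-n}\big)(z).\tag{5.4}$$

We first bound the kernel of $\mathsf T^n$ for $1\le n\le s$. Run $M$ independent walks from $z$, and let $O$ be the number of times before $n$ at which two of them coincide. The product of the factors $V$ is at most $e^{Cb^2O}$. Khas'minskii's lemma gives $\mathbf Ee^{cO/\sqrt\ell}\le2$. So the event $O>b^{-2}$ contributes at most $Ce^{-cN^{\delta/2}}$ to the kernel, and off this event the product is bounded. By Stirling's formula, the $n$-step transition probabilities of the walks are at most $Cg_n$. Hence
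$$\mathsf T^n(z,z')\lesssim\bar g_n(z-z').$$

The product $g_n(z-z')g_{\tau-n}(z'-y)$ equals $g_\tau(z-y)$ times a Gaussian density in $z'$ with variance between $n/4$ and $n$. For $k\in\{0,1,2\}$, the set $\{\mathfrak n\ge k\}$ lies in a bounded number of subspaces of codimension $k$. Therefore
$$\sum_{z':\,\mathfrak n(z')\ge k}\bar g_n(z-z')\,\bar g_{\tau-n}(z'-y)\lesssim n^{-k/2}\,\bar g_\tau(z-y).$$
By Lemma 5.2, the sum (5.4) is at most $\tilde O(\bar g_\tau(z-y))$ times
$$\kappa+\ell^{-1}+\sum_{n=1}^{2\ell}\Big(\ell^{-2}+\ell^{-3/2}n^{-1/2}+(\kappa+\ell^{-1})n^{-1}\Big)\lesssim\kappa+\ell^{-1}.$$
This proves the proposition. ∎
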